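\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{ques*}{Question}

\DeclareMathOperator{\wt}{Wt}
\DeclareMathOperator{\Prod}{Prod}
\DeclareMathOperator{\Match}{Match}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lmax}{\lambda_{\max}}

\begin{document}

\title{Approximating Quantum Max-Cut using the closest product state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a classical polynomial time $0.69$-approximation algorithm for
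Quantum Max-Cut on arbitrary weighted graphs. The best ratio known
before was $0.614$. The algorithm rests on a new upper bound for the
optimum, obtained by adapting a maximum modulus argument of Alon and
Kozma \cite{AK13} from colorings to product states.
\end{abstract}

\maketitle

\section{Quantum Max-Cut}

Attach a qubit to every vertex of a graph on $\{1,\dotsc,n\}$ whose edges
carry weights $A=\{a_{ij}\}$, $a_{ij}\ge 0$. The transposition $(ij)$
acts on $(\C^2)^{\otimes n}$ by swapping two factors, and we set
\[
\Delta_A=\sum_{i<j}a_{ij}\big(\id-(ij)\big).
\]
A \emph{state} is a unit vector $\varphi\in(\C^2)^{\otimes n}$ and its
\emph{energy} is $\langle\varphi,\Delta_A\varphi\rangle$. A vector of the
standard basis is a $2$-coloring of the graph, and its energy is the
weight of the corresponding cut. \emph{Quantum Max-Cut} is the problem
of maximizing the energy over all states. The maximum is the largest
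eigenvalue of $\Delta_A$, which we denote by $\lmax(A)$. In physical
terms one is looking for the ground state of the Heisenberg
antiferromagnet. In terms of the symmetric group, $\lmax(A)$ is the
largest eigenvalue of the Laplacian of the interchange process in the
representations with at most two rows.

Computing $\lmax(A)$ to inverse polynomial accuracy is QMA-hard
\cite{PM17}, so one asks for a state of energy at least $\alpha\lmax(A)$
with $\alpha$ as large as possible. This has become a standard test case
for approximation algorithms for local Hamiltonians. Gharibian \& Parekh
\cite{GP19} adapted the algorithm of Goemans \& Williamson \cite{GW95}
and obtained $\alpha=0.498$ with product states, which cannot pass
$\frac12$ even on a single edge. Entangled states then brought the ratio
to $0.531$ \cite{AGM20}, $0.533$ \cite{PT21}, $0.562$ \cite{L22},
$0.595$ \cite{LP24}, $0.599$ \cite{JKKSW24}, $0.603$ \cite{GSS25} and
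$0.611$ \cite{ALMPS25}.

Much of this progress came from better \emph{upper} bounds on $\lmax(A)$.
Write $\wt(A)=\sum_{i<j}a_{ij}$ and let $\Match(A)$ be the largest weight
of a matching. The following was conjectured, and reduced to the
unweighted case, by Apte, Parekh \& Sud \cite{APS25}.

\begin{thm*}[Bakshi, Basu, Kothari \& Li \cite{BBKL26}]
For every $A$,
\begin{equation}\label{eq:BBKL}
\lmax(A)\le\wt(A)+\Match(A).
\end{equation}
\end{thm*}

\noindent It gives the ratio $0.614$, the best known until now. It also
shows that some tensor product of one- and two-qubit states achieves
$\frac58$, though not how to find it \cite{APS25,BBKL26}. Crosta,
Saubanere \& Huber \cite{CSH26} reached $0.651$ with a hybrid algorithm
which assumes access to the ground state of an auxiliary XY Hamiltonian.
We show that a classical algorithm, with no oracle, does better than all
of these.

\begin{thm*}
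There is a classical randomized polynomial time algorithm which, given
non-negative rational weights $A$, outputs a description of a state
$\varphi$ with
\[
\E\langle\varphi,\Delta_A\varphi\rangle\ge 0.69\,\lmax(A).
\]
\end{thm*}

\noindent The description is a circuit of $O(n^2)$ one- and two-qubit
gates, and the algorithm also computes the energy of $\varphi$. The proof
does not use (\ref{eq:BBKL}), and its numerical part comes down to four
quadratic polynomials, which can be checked by hand.

The weakness of (\ref{eq:BBKL}) is the term $\wt(A)$, which treats every
graph as if it were bipartite. Let $\Prod(A)$ be the largest energy of a
product state. Our main tool is an edge by edge version of the inequality
\begin{equation}\label{eq:new}
\lmax(A)\le\Prod(A)+\sqrt{\Prod(A)\Match(A)}.
\end{equation}
Together with (\ref{eq:BBKL}), it also raises the $\frac58$ above to
$\frac23$ (corollary \ref{cor:twothirds}).

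The idea comes from the work of Alon \& Kozma on the Aldous order
\cite[\S 4]{AK13}. They need upper bounds on the largest eigenvalue of
$\Delta_A$ in certain representations. For one of these they view an
eigenvector as a function on colorings and read the eigenvalue equation
at a coloring where this function has maximal modulus. We take the
maximum over all product states instead. Since these form a manifold, the
maximum now comes with a condition on second derivatives, and we will see
that this condition produces a point of the matching polytope.

Several other ingredients have a history. The vanishing of the first
derivatives at the closest product state underlies the generalized
Schmidt decomposition of \cite{CHS00}. Optimality conditions at such a
maximizer were used for de Finetti theorems by Jeronimo, Wu \& Xu
\cite{JWX26}, under the name argmax rounding. Comparisons of ground
states with product states by other methods go back at least to
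Brand\~ao \& Harrow \cite{BH16}. Our states use the commuting circuits of
Anshu, Gosset \& Morenz \cite{AGM20} and King \cite{K23}, with angles
read off a fractional matching as in the algorithms for the EPR
Hamiltonian in \cite{ALMPS25,JN25}. What we add on this side is to place
all spins in one plane, so that a single circuit helps every edge of a
non-bipartite graph, and to tilt the axis of the circuit, so that
triangles do little harm.

We do not determine the optimal ratio, and there is no reason to think
that it is $0.69$. Under the Unique Games Conjecture and a vector-valued
Borell inequality it is at most about $0.956$ \cite{HNPTW23}. The
following seems a reasonable next step.

\begin{ques*}
Is there a polynomial time $\frac34$-approximation? Does corollary
\ref{cor:twothirds} hold with $\frac34$ in place of $\frac23$?
\end{ques*}

\noindent The star with three edges shows that the corollary cannot hold
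with a constant larger than $\frac34$.

\section{Some facts on qubits and matchings}\label{sec:facts}

Inner products are linear in the second variable, and the norm of a
matrix is its $l^2$ operator norm. We write $X_i,Y_i,Z_i$ for the Pauli
matrices acting on the $i^\textrm{th}$ qubit, so that
\begin{equation}\label{eq:pauli}
\id-(ij)=\tfrac12\big(1-X_iX_j-Y_iY_j-Z_iZ_j\big).
\end{equation}
The expectation of this operator in a state is the \emph{energy of the
edge} $ij$. It lies in $[0,2]$.

A unit vector $z\in\C^2$ has a \emph{Bloch vector} $v\in\R^3$, the unit
vector of the expectations of $X,Y,Z$. In a product state
$z_1\otimes\dotsb\otimes z_n$ with Bloch vectors $v_i$ the energy of the
edge $ij$ is
\begin{equation}\label{eq:bloch}
1-|\langle z_i,z_j\rangle|^2=|\det(z_i,z_j)|^2=\tfrac12(1-v_i\cdot v_j).
\end{equation}
For $z=(\alpha,\beta)$ we put $z^\perp=(-\bar\beta,\bar\alpha)$. Then
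$z,z^\perp$ is an orthonormal basis, and
\begin{equation}\label{eq:perp}
\det(z^\perp,w^\perp)=\overline{\det(z,w)}.
\end{equation}
Finally, let $\omega=e_1\otimes e_2-e_2\otimes e_1$. The state
$\omega/\sqrt2$ is the \emph{singlet}.

\subsection{Matchings}
Take a matching of maximal weight and extend it, by edges of weight $0$
if necessary, so that it misses at most one vertex. Put a singlet on each
of its edges and $e_1$ on the remaining vertex, if there is one. We call
the result the \emph{matching state} (it is used in many of the papers
cited above, e.g.\ \cite{LP24}). An edge of the matching has energy $2$.
Every other edge has energy $\frac12$, because one of its two qubits is
maximally mixed and independent of the other. So the matching state has
energy
\begin{equation}\label{eq:matchstate}
\tfrac12\wt(A)+\tfrac32\Match(A).
\end{equation}

Let $\M$ be the \emph{matching polytope}, the convex hull of the
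indicator vectors of all matchings on $\{1,\dotsc,n\}$. Clearly
$\sum_{i<j}a_{ij}y_{ij}\le\Match(A)$ for $y\in\M$. By Edmonds' theorem
\cite{E65}, a non-negative vector $y=(y_{ij})$, with $y_{ij}=y_{ji}$, is
in $\M$ if and only if
\begin{equation}\label{eq:edmonds}
\sum_{j\ne i}y_{ij}\le1\quad\text{for all }i,\qquad
\sum_{\{i,j\}\subset U}y_{ij}\le\frac{|U|-1}2\quad
\text{for all $U$ of odd size.}
\end{equation}
We will get points of $\M$ from the following elementary observation.

\begin{lem}\label{lem:skew}
Let $B=(b_{ij})$ be a complex $n\times n$ matrix with $B^T=-B$ and
$\|B\|\le1$. Then $y_{ij}=|b_{ij}|^2$ defines a point of $\M$.
\end{lem}
\begin{proof}
Each row of $B$ has length at most $1$, which is the first condition in
(\ref{eq:edmonds}). If $|U|$ is odd, the principal submatrix $B_U$ is
antisymmetric of odd order, and hence singular. It therefore has at most
$|U|-1$ non-zero singular values, each at most $1$. The sum of their
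squares is $2\sum_{\{i,j\}\subset U}y_{ij}$, and the second condition
follows.
\end{proof}

\section{The closest product state}\label{sec:upper}

Let $\psi$ be an eigenvector of $\Delta_A$ with eigenvalue $\lmax(A)$ and
define
\[
f(z_1,\dotsc,z_n)=\langle\psi,z_1\otimes\dotsb\otimes z_n\rangle,
\]
a non-zero multilinear form on $(\C^2)^n$. Since $\Delta_A$ is
self-adjoint,
\begin{equation}\label{eq:eigen}
\lmax(A)f(z)=\sum_{i<j}a_{ij}\big(f(z)-f(z^{ij})\big),
\end{equation}
where $z^{ij}$ is $z$ with $z_i$ and $z_j$ exchanged.

From now on fix unit vectors $z_1,\dotsc,z_n$ at which $|f|$ is maximal,
and multiply $\psi$ by a scalar so that $f(z)=1$. Let $f_i$ be the value
of $f$ when $z_i$ is replaced by $z_i^\perp$. For $i\ne j$ let $c_{ij}$
be the value when both $z_i$ and $z_j$ are so replaced, and put
$c_{ii}=0$. Thus $C=(c_{ij})$ is a complex symmetric matrix.

\begin{lem}\label{lem:hessian}
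We have $f_i=0$ for all $i$, and $\|C\|\le1$.
\end{lem}
\begin{proof}
Let $t\in\C^n$. The vector $z_i+t_iz_i^\perp$ has length
$(1+|t_i|^2)^{1/2}$. Evaluate $f$ at these vectors and use multilinearity
and the maximality of $z$. As $t\to0$ this gives
\[
\re\Big(1+\sum_if_it_i+\tfrac12t^TCt\Big)+O(\|t\|^3)
\le\prod_i(1+|t_i|^2)^{1/2}=1+\tfrac12\|t\|^2+O(\|t\|^4).
\]
The linear term must vanish, so all $f_i$ are $0$. The quadratic terms
then give $\re t^TCt\le\|t\|^2$ for every $t$, and multiplying $t$ by a
phase we get $|t^TCt|\le\|t\|^2$. Since $C$ is symmetric, for unit
vectors $s$ and $t$ we have
\[
4|s^TCt|=\big|(s+t)^TC(s+t)-(s-t)^TC(s-t)\big|
\le\|s+t\|^2+\|s-t\|^2=4.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:upper}
For every $A$ there are unit vectors $v_1,\dotsc,v_n\in\R^3$ and a point
$y\in\M$ such that, with $p_{ij}=\frac12(1-v_i\cdot v_j)$,
\[
\lmax(A)\le\sum_{i<j}a_{ij}\big(p_{ij}+\sqrt{p_{ij}y_{ij}}\big).
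\]
\end{lem}
\begin{proof}
Let $v_i$ be the Bloch vector of $z_i$ and let $d_{ij}=\det(z_i,z_j)$, so
that $p_{ij}=|d_{ij}|^2$ by (\ref{eq:bloch}). We have
\[
z_i\otimes z_j-z_j\otimes z_i=d_{ij}\,\omega.
\]
Expand $\omega$ in the orthonormal basis formed by the vectors
$u\otimes u'$ with $u\in\{z_i,z_i^\perp\}$ and $u'\in\{z_j,z_j^\perp\}$.
The coefficient of $u\otimes u'$ is $\overline{\det(u,u')}$. Hence the
coefficient of $z_i\otimes z_j$ is $\overline{d_{ij}}$, and by
(\ref{eq:perp}) that of $z_i^\perp\otimes z_j^\perp$ is $d_{ij}$. The two
mixed terms contribute nothing to $f$, because $f_i=f_j=0$. We conclude
that
\[
f(z)-f(z^{ij})=d_{ij}\big(\overline{d_{ij}}+d_{ij}c_{ij}\big)
=p_{ij}+d_{ij}b_{ij},\qquad\text{where }b_{ij}=d_{ij}c_{ij}.
\]
Put $y_{ij}=|b_{ij}|^2$. Then $|d_{ij}b_{ij}|=\sqrt{p_{ij}y_{ij}}$, and
the required inequality follows from (\ref{eq:eigen}).

It remains to show that $y\in\M$. The matrix $B=(b_{ij})$ is
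antisymmetric, since $(d_{ij})$ is antisymmetric and $C$ is symmetric. To
bound its norm write $z_i=(\alpha_i,\beta_i)$, so that
$d_{ij}=\alpha_i\beta_j-\beta_i\alpha_j$. For $s\in\C^n$ let
$s'=(\alpha_is_i)_i$ and $s''=(\beta_is_i)_i$, and note that
$\|s'\|^2+\|s''\|^2=\|s\|^2$. By lemma \ref{lem:hessian} and
Cauchy--Schwarz,
\[
|s^TBt|=\big|(s')^TCt''-(s'')^TCt'\big|
\le\|s'\|\,\|t''\|+\|s''\|\,\|t'\|\le\|s\|\,\|t\|.
\]
So $\|B\|\le1$ and lemma \ref{lem:skew} applies.
\end{proof}

\begin{corollary}\label{cor:twothirds}
Inequality (\ref{eq:new}) holds for every $A$. Further, either the best
product state or the matching state has energy at least
$\frac23\lmax(A)$.
\end{corollary}
\begin{proof}
In lemma \ref{lem:upper} we have $\sum a_{ij}p_{ij}\le\Prod(A)$ and
$\sum a_{ij}y_{ij}\le\Match(A)$, so (\ref{eq:new}) follows by
Cauchy--Schwarz. Let $e$ be the larger of the two energies. If
$\Match(A)\le e/4$ then (\ref{eq:new}) gives $\lmax(A)\le\frac32e$.
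Otherwise (\ref{eq:BBKL}) and (\ref{eq:matchstate}) give
\[
\lmax(A)\le2\big(\tfrac12\wt(A)+\tfrac32\Match(A)\big)-2\Match(A)
\le\tfrac32e.\qedhere
\]
\end{proof}

\subsection{A convex relaxation}
We have no efficient way of finding the vectors $z_i$, so we drop the
restriction on the dimension. Define
\begin{equation}\label{eq:rel}
\Rel(A)=\max\sum_{i<j}a_{ij}\big(p_{ij}+\sqrt{p_{ij}y_{ij}}\big),\qquad
p_{ij}=\tfrac12(1-u_i\cdot u_j),
\end{equation}
where the maximum is over all unit vectors $u_1,\dotsc,u_n\in\R^n$ and
all $y\in\M$. Lemma \ref{lem:upper} gives
\begin{equation}\label{eq:relbound}
\lmax(A)\le\Rel(A).
\end{equation}

This is a convex program. Take as variables the off-diagonal entries of
the Gram matrix of the $u_i$, the $y_{ij}$, and new variables $h_{ij}$
subject to
\[
\begin{pmatrix}p_{ij}&h_{ij}\\h_{ij}&y_{ij}\end{pmatrix}\succeq0.
\]
The objective becomes the linear function $\sum a_{ij}(p_{ij}+h_{ij})$.
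The constraints are semidefinite ones together with (\ref{eq:edmonds}),
and the latter can be separated in polynomial time \cite{PR82}. The
feasible set is bounded, and contains a ball of radius $1/(8n)$ around
the point $p_{ij}=\frac12$, $y_{ij}=1/(2n)$, $h_{ij}=0$. Hence for any
fixed $\epsilon>0$ the ellipsoid method \cite{GLS88} finds, in polynomial
time, a feasible point of value at least $\Rel(A)-\epsilon\wt(A)$.

Three comments may help to place these bounds.

1. Had we maximized $|f|$ only over $2$-colorings, as in \cite{AK13}, the
monochromatic edges would have dropped out of (\ref{eq:eigen}) and every
other edge would have contributed at most $2a_{ij}$. This bounds
$\lmax(A)$ by twice the maximal cut. Lemma \ref{lem:hessian} is what
prevents many edges at one vertex from contributing $2a_{ij}$ together.

2. Both (\ref{eq:new}) and (\ref{eq:relbound}) are equalities when $A$ is
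supported on a matching.

3. The numbers $u_i\cdot u_j$ are not correlations in the state $\psi$.
The algorithms leading to $0.614$ round vectors whose inner products
stand for $\frac13\langle X_iX_j+Y_iY_j+Z_iZ_j\rangle$. An edge of energy
$1$ then has inner product only $-\frac13$, and is invisible to the
matching. In (\ref{eq:rel}), an edge of value $1$ has
$y_{ij}=(1-p_{ij})^2/p_{ij}$. So either its two vectors are nearly
antipodal, or it receives a sizeable share of the matching.

\section{Proof of the main theorem}\label{sec:main}

Fix unit vectors $u_1,\dotsc,u_n\in\R^n$ and $y\in\M$, and let $p_{ij}$
be as in (\ref{eq:rel}). We build a state in two steps. The first uses
only $y$ and creates the entanglement. The second uses only the $u_i$ and
rotates each qubit separately.

For the first step put
\[
P_k=0.6X_k+0.8Y_k,\qquad Q_k=-0.8X_k+0.6Y_k.
\]
The triple $P_k,Q_k,Z_k$ obeys the same relations as $X_k,Y_k,Z_k$.
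Define $t_{ij}=t_{ji}\in[0,\pi/2]$ by $\cos t_{ij}=e^{-0.18y_{ij}}$, and
let
\[
U=\prod_{i<j}\exp\big(-\tfrac{\ii}2t_{ij}P_iP_j\big),\qquad
\chi=U\,e_1^{\otimes n},
\]
where $Ze_1=e_1$. The factors of $U$ commute. We write
$\langle\,\cdot\,\rangle$ for expectation in the state $\chi$. The next
lemma is a variant of a computation of King \cite[Lemma 9]{K23}.

\begin{lem}\label{lem:circuit}
Fix $i\ne j$. With all products taken over $k\ne i,j$, define $\zeta$,
$\eta$ and $g$ by
\[
\zeta\pm\eta=\prod_k\cos(t_{ik}\mp t_{jk}),\qquad
g=0.48\sin t_{ij}\Big(\prod_k\cos t_{ik}+\prod_k\cos t_{jk}\Big).
\]
Then $\langle Z_iX_j\rangle=\langle X_iZ_j\rangle=0$ and
\[
\langle Z_iZ_j\rangle=\zeta,\qquad
\langle X_iX_j\rangle=0.64\eta+g,\qquad
\langle Y_iY_j\rangle=0.36\eta-g.
\]
\end{lem}
\begin{proof}
The operator $Z_1\dotsm Z_n$ commutes with $U$ and so fixes $\chi$. It
anticommutes with $Z_iX_j$ and with $X_iZ_j$, which gives the first
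claim.

In the state $e_1^{\otimes n}$ the qubits are independent, $Z_k$ has
expectation $1$, $Q_k$ has expectation $0$, and the commuting operators
$P_k$ are distributed as independent uniform signs. In this proof $\E$
denotes the average over these signs. Since $P_iP_j$ commutes with $U$ we
have $\langle P_iP_j\rangle=0$.

Let $\Phi_i=\sum_{k\ne i,j}t_{ik}P_k$ and
$\Phi_j=\sum_{k\ne i,j}t_{jk}P_k$, and let $V$ be $U$ without the factor
of the edge $ij$. As $Z_i$ and $Q_i$ anticommute with $P_i$,
\begin{align*}
V^*Z_iV&=Z_ie^{-\ii P_i\Phi_i}=Z_i\cos\Phi_i+Q_i\sin\Phi_i,\\
V^*Q_iV&=Q_ie^{-\ii P_i\Phi_i}=Q_i\cos\Phi_i-Z_i\sin\Phi_i,
\end{align*}
and likewise for $j$. The omitted factor commutes with $Z_iZ_j$ and with
$Q_iQ_j$. Hence
\[
\langle Z_iZ_j\rangle=\E\cos\Phi_i\cos\Phi_j,\qquad
\langle Q_iQ_j\rangle=\E\sin\Phi_i\sin\Phi_j.
\]
The sum and the difference of these two numbers are
$\E\cos(\Phi_i\mp\Phi_j)=\prod_k\cos(t_{ik}\mp t_{jk})$, so they equal
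$\zeta$ and $\eta$ respectively. The formula for $U^*Q_iU$ is the one for
$V^*Q_iV$ with $\Phi_i+t_{ij}P_j$ in place of $\Phi_i$, and therefore
\[
\langle Q_iP_j\rangle=-\E\,P_j\sin(\Phi_i+t_{ij}P_j)
=-\sin t_{ij}\prod_k\cos t_{ik}.
\]
Adding the same identity with $i$ and $j$ exchanged gives
$0.48\langle Q_iP_j+P_iQ_j\rangle=-g$. Now substitute $X=0.6P-0.8Q$ and
$Y=0.8P+0.6Q$.
\end{proof}

For the second step let $\xi,\xi'$ be independent standard Gaussian
vectors in $\R^n$, and let $\theta_k$ be the argument of the point
$(\xi\cdot u_k,\,\xi'\cdot u_k)$ of the plane. By \cite[Lemma 2.1]{BOV14}
in rank $2$, we have $\E\cos(\theta_i-\theta_j)=F(u_i\cdot u_j)$, where
\begin{equation}\label{eq:F}
F(t)=\frac\pi4\sum_{k\ge0}\binom{2k}{k}^2\frac{t^{2k+1}}{16^k(k+1)}
=\frac\pi4\Big(t+\frac{t^3}8+\frac{3t^5}{64}+\frac{25t^7}{1024}
+\dotsb\Big).
\end{equation}
Equivalently,
\[
\E\,\tfrac12\big(1-\cos(\theta_i-\theta_j)\big)=R(p_{ij}),\qquad
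R(p):=\tfrac12\big(1-F(1-2p)\big).
\]
The \emph{circuit state} is
\[
\varphi=\prod_k\exp\big(-\tfrac{\ii}2\theta_kY_k\big)\,\chi.
\]
To estimate its energy define, for $r,s\in[0,1]$,
\begin{gather*}
K(s)=0.694+0.274s^2,\qquad L(s)=0.47s+0.043s^2,\\
\Gamma(r,s)=r\big(K(s)+L(s)\big)+\big(1-K(s)\big)\min\{\tfrac12,\,0.64r\}.
\end{gather*}

\begin{lem}\label{lem:edge}
The expected energy of the edge $ij$ in the circuit state is at least
$\Gamma\big(R(p_{ij}),\sqrt{y_{ij}}\big)$.
\end{lem}
\begin{proof}
Conjugation by the rotations fixes $Y_iY_j$ and takes $X_iX_j+Z_iZ_j$ to
$\cos(\theta_i-\theta_j)(X_iX_j+Z_iZ_j)$ plus a multiple of
$Z_iX_j-X_iZ_j$. By (\ref{eq:pauli}) and lemma \ref{lem:circuit}, the
energy of the edge is exactly
\begin{equation}\label{eq:exact}
\frac{1-\zeta-\eta}2+\frac{1-\cos(\theta_i-\theta_j)}2\,
\big(\zeta+0.64\eta+g\big).
\end{equation}
The numbers $\zeta,\eta,g$ are not random, so taking expectation replaces
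the second fraction by $r=R(p_{ij})$.

Write $s=\sqrt{y_{ij}}$. By the first condition in (\ref{eq:edmonds}),
both $\prod_k\cos t_{ik}$ and $\prod_k\cos t_{jk}$ are at least
$e^{-0.18(1-s^2)}$. Next expand
\[
\zeta\pm\eta=\prod_k\big(\cos t_{ik}\cos t_{jk}\pm\sin t_{ik}\sin t_{jk}\big).
\]
All the sines and cosines are non-negative. The terms in which the second
summand is chosen an even number of times add up to $\zeta$, and the
others to $\pm\eta$. Hence
\[
\eta\ge0,\qquad \zeta+\eta\le1,\qquad
\zeta\ge\prod_k\cos t_{ik}\cos t_{jk}\ge e^{-0.36(1-s^2)}.
\]
Let $\mu=\min\{\frac12,0.64r\}$. Since $1-\zeta-\eta$ and $\eta$ are both
non-negative, the expectation of (\ref{eq:exact}) is at least
\[
(1-\zeta-\eta)\mu+\eta\mu+r(\zeta+g)=r(\zeta+g)+(1-\zeta)\mu.
\]
This is non-decreasing in $g$, and also in $\zeta$ because $\mu\le r$. So
we are done once we show $\zeta\ge K(s)$ and $g\ge L(s)$.

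For $\zeta$ we use $e^x\ge1+x$ and $e^{-0.27}>0.763$:
\[
\zeta\ge e^{-0.27}e^{0.36(s^2-1/4)}\ge0.763\,(0.91+0.36s^2)\ge K(s).
\]
For $g$ we use $e^x-1\ge x(1+x/4)^2$, valid for $x\ge0$, then
$0.576e^{-0.18}>0.481$, and finally $s^3\ge s^2-s/4$:
\begin{align*}
g&\ge0.96\sqrt{1-e^{-0.36s^2}}\;e^{-0.18(1-s^2)}
=0.96\,e^{-0.18}\sqrt{e^{0.36s^2}-1}\\
&\ge0.481\,(s+0.09s^3)\ge0.481\,(0.9775s+0.09s^2)\ge L(s).\qedhere
\end{align*}
\end{proof}

The circuit state does poorly, relative to (\ref{eq:rel}), on edges with
a large $y_{ij}$, and these are the edges on which the matching state
does well. The following inequality, proved in the appendix, says that
weights $\frac56$ and $\frac16$ balance the two.

\begin{lem}\label{lem:numeric}
For all $p,s\in[0,1]$,
\[
\tfrac56\,\Gamma\big(R(p),s\big)+\tfrac16\big(\tfrac12+\tfrac32s^2\big)
\ge0.69\,\big(p+s\sqrt p\big)+0.003.
\]
\end{lem}

\begin{proof}[Proof of the theorem]
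The algorithm finds a feasible point $(u,y)$ of (\ref{eq:rel}) whose
value is at least $\Rel(A)-0.001\wt(A)$, and samples the circuit state of
this point. It also finds a matching of maximal weight \cite{E65} and
forms the matching state. It computes the two energies from
(\ref{eq:exact}) and (\ref{eq:matchstate}) and outputs the state with the
larger one. All this takes polynomial time.

Denote the two energies by $e_{\mathrm c}$ and $e_{\mathrm m}$. Since
$y\in\M$, (\ref{eq:matchstate}) gives
$e_{\mathrm m}\ge\sum a_{ij}(\frac12+\frac32y_{ij})$. By lemmas
\ref{lem:edge} and \ref{lem:numeric},
\begin{align*}
\E\max\{e_{\mathrm c},e_{\mathrm m}\}
&\ge\tfrac56\,\E e_{\mathrm c}+\tfrac16\,e_{\mathrm m}\\
&\ge\sum_{i<j}a_{ij}\Big(\tfrac56\,\Gamma\big(R(p_{ij}),\sqrt{y_{ij}}\big)
+\tfrac16\big(\tfrac12+\tfrac32y_{ij}\big)\Big)\\
&\ge0.69\sum_{i<j}a_{ij}\big(p_{ij}+\sqrt{p_{ij}y_{ij}}\big)+0.003\wt(A)\\
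&\ge0.69\Rel(A)+0.002\wt(A).
\end{align*}
By (\ref{eq:relbound}) this is at least $0.69\lmax(A)+0.002\wt(A)$. The
last term leaves room to compute the vectors, the Gaussian samples, the
angles and the energies with only inverse polynomial accuracy.
\end{proof}

\appendix

\section{The numerical inequality}

Here we prove lemma \ref{lem:numeric}. After multiplying by $\frac65$, it
is enough to show that
\begin{equation}\label{eq:goal}
\Gamma\big(R(p),s\big)+0.1+0.3s^2-0.828\,\big(p+s\sqrt p\big)\ge0.004.
\end{equation}
We replace $R(p)$ and $\sqrt p$ by piecewise linear functions, after
which only the break points need to be examined. Let $r(p)$ and $x(p)$ be
the linear interpolations of the following values.
\[
\begin{array}{c|cccc}
p&0&0.5&0.82&1\\\hline
r(p)&0&0.484&0.764&0.95\\
x(p)&0.4&0.72&0.908&1.002
\end{array}
\]

\begin{lem}\label{lem:polygon}
For $p\in[0,1]$ we have $R(p)\ge r(p)$ and $\sqrt p\le x(p)$.
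\end{lem}
\begin{proof}
For every $c>0$ we have $\sqrt p\le(p+c^2)/(2c)$. Take $c=0.8$, $0.85$
and $0.95$ on the three intervals respectively. The right-hand side is
linear in $p$ and is at most $x(p)$ at both ends of the interval. This
proves the second claim.

The coefficients in (\ref{eq:F}) are positive and $F(1)=1$, so
$F(t)\le t$ on $[0,1]$. Hence $R(p)\ge p\ge r(p)$ for $p\le\frac12$. For
$p\ge\frac12$ we have $R(p)=\frac12(1+F(t))$ with $t=2p-1\in[0,1]$. Let
$F_0$ be the sum of the four terms displayed in (\ref{eq:F}). On $[0,1]$
we have $F\ge F_0$, and $F_0$ is convex, so $F$ lies above every tangent
of $F_0$. Now
\begin{align*}
F_0(\tfrac12)&=0.40627\dotsc,&F_0'(\tfrac12)&=0.87263\dotsc,\\
F_0(\tfrac34)&=0.64176\dotsc,&F_0'(\tfrac34)&=1.03320\dotsc.
\end{align*}
The tangent at $\frac12$ exceeds $-0.032$ at $t=0$ and $0.528$ at
$t=0.64$. The tangent at $\frac34$ exceeds $0.528$ at $t=0.64$ and $0.9$
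at $t=1$. These are the values of $2r(p)-1$ at $p=0.5$, $0.82$ and $1$,
and the first claim follows.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:numeric}]
Fix $s\in[0,1]$. Since $K(s)<1$, the function $r\mapsto\Gamma(r,s)$ is
increasing and concave. By lemma \ref{lem:polygon}, the left-hand side of
(\ref{eq:goal}) is at least
\[
D(p,s)=\Gamma\big(r(p),s\big)+0.1+0.3s^2-0.828\,\big(p+s\,x(p)\big).
\]
On each of the three intervals $D$ is concave in $p$, so its minimum over
$[0,1]$ is attained at one of the four break points. At the first three
we have $0.64r<\frac12$, and then
\[
\Gamma(r,s)=r\,(0.88984+0.47s+0.14164s^2).
\]
At the last we have $\Gamma(0.95,s)=0.8123+0.4465s+0.16415s^2$. Rounding
every coefficient down we get
\begin{align*}
D(0,s)&\ge0.100-0.332s+0.300s^2,\\
D(0.5,s)&\ge0.116-0.369s+0.368s^2,\\
D(0.82,s)&\ge0.100-0.393s+0.408s^2,\\
D(1,s)&\ge0.084-0.384s+0.464s^2.
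\end{align*}
The minimum of $c_0-c_1s+c_2s^2$ is $c_0-c_1^2/(4c_2)$. For the four
polynomials above it exceeds $0.008$, $0.023$, $0.005$ and $0.004$
respectively. This proves (\ref{eq:goal}).
\end{proof}

\end{document}
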